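# The Harish-Chandra principle for arbitrary algebraic $G$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harish-Chandra's principle says that an irreducible representation weakly contained in $L^2(G)$ is either isolated modulo the center or embeds in a properly parabolically induced representation. We prove it for $L^2(X)$, where $X$ is any semialgebraic $G$-space. We do not assume that $X$ is homogeneous, spherical, unimodular or tempered. More precisely, the Plancherel measure of $L^2(X)$ is equivalent to a locally finite sum of Lebesgue measures on rational families of induced representations. It follows that the discrete series of all algebraic homogeneous spaces of $G$ have infinitesimal characters in a single lattice.

## 1. Introduction

### 1.1 Previous results

Bradd, Higson and Yuncken [BHY, Theorem 6.1.1] give a geometric proof of the following theorem of Harish-Chandra, Langlands and Trombi. A tempered irreducible representation of a real reductive group $G$ is either isolated in the tempered dual modulo the center, or embeds in a representation induced from a tempered representation of a proper Levi subgroup, and not both.

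This is a statement about $L^2(G)$. The best results I know for other spaces are the following.

* **Symmetric spaces.** The Plancherel formula is due to Delorme [Dl] and van den Ban–Schlichtkrull [BS]. Afgoustidis, Hochs, Nishikawa and Song [AHNS] deduce an exact description of the support by induced representations.
* **Unimodular real spherical spaces.** Krötz, Kuit, Opdam and Schlichtkrull [KKOS, Theorem 1.1] prove that infinitesimal characters of discrete series lie in a lattice, as do the real parts for twisted discrete series. Delorme, Knop, Krötz and Schlichtkrull [DKKS] use this to build $L^2(G/H)$ from twisted discrete series of boundary degenerations.
* **General algebraic $G/H$.** Benoist and Kobayashi [BK] characterize when $L^2(G/H)$ is tempered; see also [MO]. Harris and Oshima [HO] describe the support asymptotically in the unimodular case, and identify its members away from a bounded-width neighborhood of certain walls.

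The authors of [KKOS, §1] state their belief that the infinitesimal characters of discrete series form a discrete set for every real algebraic homogeneous space. Theorem C below proves this.

### 1.2 Setting

Let $\mathbf G\subset SL_n$ be a connected reductive group over $\mathbb R$, stable under transposition. Let $G$ be a Lie group with a homomorphism $\iota:G\to\mathbf G(\mathbb R)$ having finite kernel and open image. Every group in Harish-Chandra's class has this form: combine $\mathrm{Ad}$ with the transfer of $G/[G^0,G^0]$ to its identity component. As a finite cover of a Nash group, $G$ is a Nash group [Su], so semialgebraic notions make sense on it.

Let $X$ be a semialgebraic set with a semialgebraic action $G\times X\to X$, not necessarily continuous. Off a subset of lower dimension, $X$ is a finite union of smooth cells. Let $L^2(X)$ be the space of square-integrable half-densities on these cells. The natural unitary representation $\Pi$ of $G$ on $L^2(X)$ is measurable, hence continuous. Let $m$ be its Plancherel measure on $\widehat G$, and put $\widehat G_X=\operatorname{supp}m$.

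Examples are the real points of any smooth $\mathbf G$-variety, and $G/H$ for any semialgebraic subgroup $H$, realized by a semialgebraic set of coset representatives.

Let $K=\iota^{-1}(SO(n))$, and let $G=KAN_0$ be an Iwasawa decomposition. Choose a maximal abelian subalgebra $\mathfrak t$ of the centralizer of $\mathfrak a$ in $\mathfrak k$. Put
$$V=\mathfrak a\oplus i\mathfrak t,\qquad T=\exp V_{\mathbb C}\subset\mathbf G(\mathbb C).$$
Let $W$ be the Weyl group of the maximal torus $T$. The form $\langle Y,Y'\rangle=\operatorname{tr}(YY')$ is positive definite on $V$ and identifies $V$ with its dual. The character and cocharacter lattices $\Lambda,\Lambda^\vee\subset V$ are commensurable and give $V$ a rational structure. We represent infinitesimal characters by $\lambda=x+iy$ with $x,y\in V$, modulo $W$.

Let $P=M_PA_PN_P$ be a standard parabolic subgroup. A representation $\sigma\in\widehat{M_P}$ has *real infinitesimal character* if that character is represented by some $x_\sigma\in V\cap\mathfrak a_P^\perp$. Then for $\nu\in\mathfrak a_P$ the unitary representation
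$$I(P,\sigma,\nu)=\operatorname{Ind}_P^G(\sigma\otimes e^{i\nu})$$
has infinitesimal character $x_\sigma+i\nu$.

A **series** is a triple $\mathfrak s=(P,\sigma,E)$ in which $\sigma$ has real infinitesimal character, $E\subset\mathfrak a_P$ is a linear subspace, and $I(P,\sigma,\nu)$ is irreducible for almost all $\nu\in E$. Its *members* are the $I(P,\sigma,\nu)$, $\nu\in E$. Let $m_{\mathfrak s}$ be the image in $\widehat G$ of Lebesgue measure on $E$. If $E=0$, this is a point mass.

### 1.3 Results

**Theorem A (structure of the spectrum).** *There are an integer $N\ge1$, a finite set $\mathcal E$ of rational subspaces of $V$, and a set $\mathfrak S$ of series with the following properties.*

1. *Every $(P,\sigma,E)\in\mathfrak S$ has $x_\sigma\in N^{-1}\Lambda$ and $E\in\mathcal E$. Each $K$-type occurs in only finitely many series in $\mathfrak S$.*
2. *The measures $m$ and $\sum_{\mathfrak s\in\mathfrak S}m_{\mathfrak s}$ have the same null sets.*
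3. *$\widehat G_X$ is exactly the set of irreducible subrepresentations of members of series in $\mathfrak S$.*

Call $\pi$ *isolated modulo the center* in a subset of $\widehat G$ if it has a neighborhood in that subset consisting of twists $\pi\otimes e^{i\nu}$, $\nu\in\mathfrak a_G$.

**Theorem B (Harish-Chandra principle for $X$).** *Every $\pi\in\widehat G_X$ satisfies exactly one of the following.*

*(i) $\pi$ is isolated modulo the center in $\widehat G_X$. If $G$ has compact center, $\pi$ is then a subrepresentation of $L^2(X)$.*

*(ii) $\pi$ embeds in a member of a series $(P,\sigma,E)\in\mathfrak S$ with $E\not\subset\mathfrak a_G$. Here $P$ is proper, and every member of the series is weakly contained in $L^2(X)$.*

**Theorem C (uniformity in the subgroup).** *There is an integer $N_G$, depending only on $(G,\iota)$, with the following properties.*

1. *Let $H\subset G$ be any closed subgroup with $H/H^0$ amenable, and let $\tau$ be a finite-dimensional unitary representation of $H$. Every $\pi$ in the support of $\operatorname{Ind}_H^G\tau$ has infinitesimal character with real part in $N_G^{-1}\Lambda$. It is either isolated modulo the center in that support, or embeds in a representation unitarily induced from a proper parabolic subgroup.*
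2. *If $H$ is semialgebraic, every irreducible subrepresentation of $L^2(G/H)$ has infinitesimal character in $N_G^{-1}\Lambda$. Even as $H$ varies, only finitely many such representations contain a given $K$-type.*

For $X=G$, Theorem B gives the theorem of [BHY]. Indeed, in (ii), evaluation at the identity shows that the normalized exponents of $\sigma\otimes e^{i\nu}$ are among those of the tempered representation $I(P,\sigma,\nu)$. So $\sigma$ is tempered by Casselman's criterion. The new content is the passage to arbitrary $X$, where the spectrum may be nontempered and have infinite multiplicities.

Some hypothesis on $H/H^0$ is necessary. Let $\Gamma\subset SL_2(\mathbb R)$ be the kernel of a surjection from a cocompact lattice onto $\mathbb Z$. The trivial representation lies in the support of $L^2(G/\Gamma)$. It is not isolated there, because the volume is infinite, and it embeds in no unitary principal series.

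We do not compute $\mathfrak S$ or the multiplicities. We use the Langlands classification, so this is not an independent proof of the classical case. Also, [BHY] allow Knapp's class of groups, which is slightly larger than Harish-Chandra's; the two agree for linear groups.

The proof runs as follows. For a dense space of vectors in $L^2(X)$, the Laplace transform of the spectral measure of the center of $U(\mathfrak g)$ is a derivative of a period integral (§5). The monodromy theorem gives it expansions with rational exponents (§4). Positivity then forces the measure to be a finite sum of analytic densities on rational affine subspaces (§3). Finally we pass from infinitesimal characters to representations (§6).

## 2. Quoted results

We use standard semialgebraic geometry [BCR, vdD], Hironaka's resolution of singularities, and the following facts.

**(R1) Reduction to real infinitesimal character** [Kn, Theorem 16.10]. Every $\pi\in\widehat G$ is equivalent to some $I(P,\sigma,\nu)$, with $\sigma\in\widehat{M_P}$ of real infinitesimal character and $\nu\in\mathfrak a_P$. The appendix records the argument in Harish-Chandra's class.

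**(R2) Admissibility** [Wa; KV, Chapter I]. The group $G$ is type I. Its irreducible unitary representations are admissible, and only finitely many have a given infinitesimal character.

Let $\mathcal R$ be the Hecke algebra of $(\mathfrak g,K)$, and let $e\in\mathcal R$ range over the idempotents of finite sets of $K$-types. A nonzero admissible module $\pi$ is irreducible if and only if $e\mathcal Re\to\operatorname{End}(e\pi)$ is onto for every $e$. Inequivalent irreducible modules give inequivalent $e\mathcal Re$-modules when these are nonzero. In particular, an irreducible module is determined by its trace on $\mathcal R$.

**(R3) Radial parts** [HC]. Let $U=\mathbf G(\mathbb C)\cap U(n)$, and let $\Delta=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})$ be the Weyl denominator. Let $z\mapsto\hat z$ be the Harish-Chandra isomorphism $Z(\mathfrak g)\to\mathbb C[V]^W$. If $c$ is a holomorphic germ at $1\in\mathbf G(\mathbb C)$, invariant under conjugation by $U$, then on $V_{\mathbb C}$
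$$\Delta\cdot(zc)\circ\exp=\partial(\hat z)\,(\Delta\cdot c\circ\exp).$$
Here $\partial(p)$ is the constant-coefficient operator with $\partial(p)e^\lambda=p(\lambda)e^\lambda$.

**(R4) Regularity and monodromy theorems** [De, II.6–7, III.2; Ka, §14]. Let $\mathcal Y\to T$ be a smooth quasi-projective morphism of relative dimension $d$, and let $\mathcal D\subset\mathcal Y$ be a relative simple normal crossing divisor. Over a dense Zariski open set $T^0$, the groups $H^d(\mathcal Y_t,\mathcal D_t;\mathbb C)$ form the local system of the algebraic Gauss–Manin connection. A relative algebraic $d$-form defines an algebraic section of the underlying bundle. The pullback of the connection to any smooth algebraic curve has regular singularities and quasi-unipotent local monodromy.

The case $\mathcal D\ne\emptyset$ follows from the case $\mathcal D=\emptyset$ by the spectral sequence of the strata of $\mathcal D$, since both properties pass to subquotients and extensions.

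We also need a standard estimate.

**Lemma 1.** *Fix a $K$-type. Then $|x_\sigma|$ is bounded over all $I(P,\sigma,\nu)$ that contain it and have $\sigma$ of real infinitesimal character.*

*Proof.* By Frobenius reciprocity, $\sigma$ contains one of finitely many types of $K\cap M_P$. The Casimir element of $M_P$ is that of $K\cap M_P$ plus a sum of squares of elements of $\mathfrak m_P$. These squares are nonpositive in a unitary representation. So the Casimir eigenvalue $|x_\sigma|^2-|\rho_{M_P}|^2$ is bounded above. ∎

## 3. Measures with tame Laplace transform

Fix an integer $N\geq 1$ and a finite set $\mathcal H\subset\Lambda\setminus\{0\}$ spanning $V$. The hyperplanes $\chi^\perp$, $\chi\in\mathcal H$, cut $V$ into open chambers $C$. Each cone $\overline C$ is generated by its *edge vectors*, the primitive vectors of $\Lambda^\vee$ on its edges. Put
$$C(R)=\{Y\in C:\ |\langle\chi,Y\rangle|>R\text{ for all }\chi\in\mathcal H\}.$$
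This set is open and convex, and $C(R)+\overline C\subset C(R)$.

An *expansion* of a function $F$ on $C(R)$ is an identity
$$F(Y)=\sum_{\alpha\in N^{-1}\Lambda}p_\alpha(Y)e^{\langle\alpha,Y\rangle}\qquad(Y\in C(R))$$
subject to two conditions. We call $\alpha$ an *exponent* if $p_\alpha\neq0$.

* The $p_\alpha$ are polynomials of bounded degree, and $\sum\|p_\alpha\|e^{\langle\alpha,Y\rangle}<\infty$ on $C(R)$.
* For each $\xi\in\overline C$, the numbers $\langle\alpha,\xi\rangle$ are bounded above as $\alpha$ runs over the exponents.

We call $F$ **$(\mathcal H,N)$-tame** if, for some $R$, it has an expansion on every $C(R)$.

An expansion converges locally uniformly on $C(R)+iV$ and may be differentiated termwise. Its coefficients are unique. To see this, write it as a finite sum $\sum Y^kh_k(Y)$ with $h_k$ periodic under $2\pi iN\Lambda^\vee$. If the sum vanishes, translation by periods shows that each $h_k$ vanishes, and hence so do its Fourier coefficients.

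**Lemma 2.** *Let $F$ be tame, $\xi\in V$ and $a\in\mathbb R$. Suppose that $F(Y+s\xi)=O(e^{as})$ as $s\to+\infty$, for each $Y\in V$.*

1. *If $\xi\in\overline C$, every exponent on $C(R)$ satisfies $\langle\alpha,\xi\rangle\le a$. Let $F_a$ be the sum of the terms with $\langle\alpha,\xi\rangle=a$. For some $\delta>0$,*
$$F(Y+s\xi)=e^{as}F_a(Y)+O(e^{(a-\delta)s})\qquad(Y\in C(R)).$$
2. *The limit $\lim_{s\to\infty}e^{-as}F(Y+s\xi)$ exists on $C'(R)$ for every chamber $C'$, and is $(\mathcal H,N)$-tame.*

*Proof.* (1) Write $\xi$ as a nonnegative combination of edge vectors of $\overline C$. On each edge vector the exponents take values in $N^{-1}\mathbb Z$ that are bounded above. Hence only finitely many values $u=\langle\alpha,\xi\rangle$ exceed any given bound.

Let $F_u$ be the sum of the terms with value $u$. Then $F_u(Y+s\xi)$ is $e^{us}$ times a polynomial in $s$. If the largest value $u$ exceeded $a$, a point $Y$ with $F_u(Y)\ne0$ would violate the hypothesis. Likewise the polynomial $e^{-as}F_a(Y+s\xi)$ is bounded for $s\geq0$, hence constant. Absolute convergence gives the error term. By uniqueness of coefficients, each $p_\alpha$ occurring in $F_a$ is invariant under translation by $\mathbb R\xi$.

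(2) Let $C$ be the chamber containing $Y+s\xi$ for $Y\in C'$ and $s$ large. It does not depend on $Y$, and $\xi\in\overline C$. If $Y\in C'(R)$, then $Y+s\xi\in C(R)$ for large $s$. By (1), the limit at $Y$ is
$$e^{-as}F_a(Y+s\xi)=\sum_{\langle\alpha,\xi\rangle=a}p_\alpha(Y)e^{\langle\alpha,Y\rangle},$$
with the required absolute convergence. If $\xi'\in\overline{C'}$, then $\xi'+s\xi\in\overline C$ for some $s$. So $\langle\alpha,\xi'\rangle=\langle\alpha,\xi'+s\xi\rangle-sa$ is bounded above on these exponents. ∎

**Proposition 3.** *Given $(\mathcal H,N)$, there are an integer $N_1$ and a finite set $\mathcal E$ of rational subspaces of $V$ with the following property. Let $\mu$ be a finite positive measure on $V_{\mathbb C}=\{x+iy\}$ such that:*

*(a) $x$ is bounded on $\operatorname{supp}\mu$, and $\int e^{\varepsilon|y|}d\mu<\infty$ for some $\varepsilon>0$;*

*(b) $\operatorname{supp}\mu\subset\bigcup_j(V_j+iV_j^\perp)$ for finitely many subspaces $V_j\subset V$;*

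*(c) $F_\mu(Y)=\int e^{\langle\lambda,Y\rangle}d\mu(\lambda)$ is $(\mathcal H,N)$-tame.*

*Then $\mu$ is a finite sum of measures $\varrho(y)\,dy$ on sets $x+iE$, where $x\in N_1^{-1}\Lambda$, $E\in\mathcal E$, and $\varrho$ is real analytic on $E$.*

*Proof.* There are finitely many intersections $\Psi$ of hyperplanes $\chi^\perp$, counting $V$ itself, and they are rational. Choose $N_1$ so that the orthogonal projection of $N^{-1}\Lambda$ to each $\Psi$ lies in $N_1^{-1}\Lambda$. Let $\mathcal E$ consist of the orthogonal complements of sets of edge vectors.

**Step 1: the real parts form a finite subset of $N_1^{-1}\Lambda$.** Assume $\mu\neq0$. Let $S$ be the compact support of the image of $\mu$ under $\lambda\mapsto x$. If $S=\{0\}$ there is nothing to prove. Otherwise take $\xi\in S$ of maximal norm and put $a=|\xi|^2$. For $x\in S$,
$$|x-\xi|^2\le2(a-\langle x,\xi\rangle).$$
Thus $\langle x,\xi\rangle\le a$, with equality only at $x=\xi$. If $\delta$ is small and $\langle x,\xi\rangle>a-\delta$, then every $V_j$ containing $x$ also contains $\xi$. By (b), $\langle y,\xi\rangle=0$ on this part of $\operatorname{supp}\mu$.

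Let $\theta_Y$ be the image of $e^{\langle\lambda,Y\rangle}\mu$ under $\lambda\mapsto\langle x,\xi\rangle$, restricted to $(a-\delta,a]$. Then
$$F_\mu(Y+s\xi)=\int e^{us}\,d\theta_Y(u)+O(e^{(a-\delta)s}).$$
Choose $C$ with $\xi\in\overline C$, and shrink $\delta$ so that Lemma 2(1) applies. For $Y\in C(R)$, let $\theta'_Y$ be $\theta_Y$ minus the point mass of weight $F_a(Y)$ at $a$. Then $\int e^{us}d\theta_Y'(u)=O(e^{(a-\delta)s})$.

Multiply by $e^{-\zeta s}$ and integrate over $s>0$. This shows that the Cauchy transform $\int(\zeta-u)^{-1}d\theta'_Y(u)$ extends holomorphically to $\operatorname{Re}\zeta>a-\delta$. By Stieltjes inversion, $\theta_Y'=0$.

The function $Y\mapsto\theta_Y((a-\delta,a))$ is real analytic on $V$ by (a). It vanishes on $C(R)$, so it vanishes at $Y=0$. Since $\mu$ is positive, $\xi$ is therefore an isolated point of $S$, and $\mu_\xi=\mu|_{\xi+iV}$ is nonzero. By dominated convergence,
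$$F_{\mu_\xi}(Y)=\lim_{s\to\infty}e^{-as}F_\mu(Y+s\xi).$$
This function is $(\mathcal H,N)$-tame by Lemma 2(2).

It is also analytic and nonzero, so some exponent $\alpha$ of $F_\mu$ on $C(R)$ has $\langle\alpha,\xi\rangle=a$. The bound $|F_\mu(Y)|\le\|\mu\|e^{|\xi||Y|}$ and Lemma 2(1) give
$$\langle\alpha,\eta\rangle\le|\xi|\,|\eta|\qquad(\eta\in\overline C),$$
with equality at $\eta=\xi$. Let $\Psi$ be the intersection of the hyperplanes $\chi^\perp$ containing $\xi$. The cone $\overline C$ contains a neighborhood of $\xi$ in $\Psi$. Differentiating along $\Psi$ at $\xi$ shows that $\xi$ is the orthogonal projection of $\alpha$ to $\Psi$. Hence $\xi\in N_1^{-1}\Lambda$.

Now $\mu-\mu_\xi$ satisfies (a)–(c) with the same $(\mathcal H,N)$, and its set of real parts is $S\setminus\{\xi\}$. We repeat the argument. It stops because $S\cap N_1^{-1}\Lambda$ is finite. So $\mu$ is a finite sum of positive measures $\mu_x$ on sets $x+iV$, with $x\in N_1^{-1}\Lambda$, each having a tame transform.

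**Step 2: the imaginary parts.** Regard one $\mu_x$ as a measure $\mu$ on $V$. Its Fourier transform $h(Y)=\int e^{i\langle y,Y\rangle}d\mu(y)$ is bounded and $(\mathcal H,N_1)$-tame.

For an edge vector $\xi$, Lemma 2 shows that $\lim_s h(Y+s\xi)$ exists on every $C(R)$ and is tame. This limit equals the Cesàro limit, which is the Fourier transform of $\mu|_{\xi^\perp}$. So we may split $\mu$ along each $\xi^\perp$ in turn without losing tameness. We may therefore assume that every edge vector is of one of two types:

* type 0: $\mu$ is carried by $\xi^\perp$;
* type 1: $\mu(\xi^\perp)=0$.

Let $E\in\mathcal E$ be the orthogonal complement of the vectors of type 0. Then $\mu$ is carried by $E$, and $h$ is invariant under translation by $E^\perp$.

If $\xi$ is an edge vector of $\overline C$ of type 1, the limit above is zero. By Lemma 2(1), every exponent on $C(R)$ then has $\langle\alpha,\xi\rangle\le-1/N_1$. Fix $Y_C\in C(R)$, and write $Y\in Y_C+\overline C$ as $Y_C+\sum s_\xi\xi$ with $s_\xi\geq0$. Deleting the terms of type 0 changes neither $h(Y)$ nor $\operatorname{pr}_EY$. The expansion now gives
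$$|h(Y)|\le c_1e^{-c_2|\operatorname{pr}_EY|}\tag{1}$$
on $Y_C+\overline C$, with $c_2>0$. Hence (1) holds on $\bigcup_CC(R')$ for some $R'$.

It remains to treat points near the walls. Fix $v\in V$ lying on no wall. For any $Y$, the real numbers $s$ with $Y+sv\notin\bigcup_C C(R')$ form at most $|\mathcal H|$ intervals, whose lengths do not depend on $Y$. So there is $L$, independent of $Y$, such that (1) holds at $Y+sv$ for all $s$ in one of the intervals $[j,j+1]$, $j=1,\dots,L$.

By (a), the functions $s\mapsto h(Y+sv)$, $Y\in V$, are holomorphic and uniformly bounded on a fixed strip around $\mathbb R$. Apply the two-constants theorem to this strip slit along $[j,j+1]$, and evaluate at $s=0$. This gives (1) for every $Y$, with new constants.

Thus $h|_E$ decays exponentially. By Fourier inversion, $\mu$ has a real analytic density on $E$. ∎

## 4. Period integrals have expansions

A holomorphic function on an open subset of a smooth complex variety is *Nash* if it is locally algebraic over the rational functions.

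Fix the following data:

* a smooth affine real variety $\mathbf Z$ and a compact set $Z_0\subset\mathbf Z(\mathbb R)$;
* a semialgebraic set $S$ of dimension $d$, with a finite positive measure $m_0$ given by a semialgebraic density;
* a semialgebraic map $b:S\to Z_0$;
* a tuple $a=(a_1,\dots,a_l)$ of holomorphic Nash functions near $\{1\}\times Z_0$ in $T\times\mathbf Z(\mathbb C)$.

For a polynomial $p$ in $l$ variables and $t\in T$ near $1$, put
$$J_p(t)=\int_Sp\big(a(t,b(s))\big)\,dm_0(s).$$

**Proposition 4.** *There are a nonzero Laurent polynomial $D$ on $T$ and data $\mathcal H,N,R$, with $N$ even, all independent of $p$, such that the following holds. The set $\Omega=\{Y\in V_{\mathbb C}:D(e^Y)\ne0\}$ contains every $C(R)+iV$. The germ $Y\mapsto J_p(e^Y)$ continues analytically along every path in $\Omega$ starting near $0$. Each resulting branch on $C(R)$ has an expansion.*

*Proof.* **Step 1: reduction to compact chains.** This is the usual treatment of convergent period integrals; compare [BB]. Discard a null set and cut $S$ into finitely many cells, open in $\mathbb R^d$, on which $b$ and the density $h$ are real Nash and $h>0$. For one cell, take the projective closure of the graph of $(b,h)$. On this $d$-dimensional variety, $b$ is a rational map and $\omega=h\,ds_1\wedge\dots\wedge ds_d$ is a rational form.

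Resolution of singularities gives a smooth projective real model $\mathbf S$ and a simple normal crossing divisor $\mathbf D$ with two properties. Up to a null set, the cell is a union $\Gamma$ of components of $(\mathbf S\setminus\mathbf D)(\mathbb R)$. The zeros and poles of $\omega$, and of the nonzero coordinates of $b$, lie in $\mathbf D$.

Near a point of $\overline\Gamma$, in suitable real coordinates, $\Gamma$ is a nonempty union of orthants, and $\omega$ and the nonzero coordinates of $b$ are Laurent monomials times units. Since $\omega$ is integrable and $b$ is bounded on $\Gamma$, no negative power occurs. So $\omega$ and $b$ are regular on a Zariski open set $\mathbf S'\supset\overline\Gamma$. Oriented by $\omega$, the set $\overline\Gamma$ is a compact chain with boundary in $\mathbf D$.

**Step 2: $J_p$ is a period.** We use the Artin–Mazur construction. Normalize the Zariski closure of the graph of $a$ and keep the étale locus. This gives an étale morphism to $T\times\mathbf Z_{\mathbb C}$ with a holomorphic section near $\{1\}\times Z_0$, along which the $a_j$ are given by regular functions.

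Pull this back by $b$ to an étale morphism $\mathcal Y\to T\times\mathbf S'_{\mathbb C}$, and let $\mathcal D$ be the preimage of $T\times\mathbf D$. For $t$ near $1$, the section lifts $\overline\Gamma$ to a continuous family of relative cycles in $(\mathcal Y_t,\mathcal D_t)$. The contribution of our cell to $J_p(t)$ is the integral over this cycle of the relative algebraic form $p(a)\omega$.

Apply (R4) and take the direct sum over the cells. We obtain an algebraic bundle $\mathcal V$ with connection on a set $T^0=\{D\ne0\}$, and a flat section $\gamma$ of $\mathcal V^*$ over the part of $T^0$ near $1$, such that
$$J_p=\langle\gamma,\omega_p\rangle$$
for algebraic sections $\omega_p$ of $\mathcal V$. Neither $\mathcal V$ nor $\gamma$ depends on $p$. Continuing $\gamma$ continues $J_p$.

**Step 3: expansions.** Let $\mathcal H$ consist of a basis of $\Lambda$ and the nonzero differences of the exponents of $D$. For large $R$, one monomial of $D$ dominates the sum of the others on each convex tube $C(R)+iV$. So these tubes lie in $\Omega$.

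Let $\mathcal S_C$ be the finite-dimensional space of flat sections of $\exp^*\mathcal V^*$ on such a tube. Translations by $2\pi i\xi$, $\xi\in\Lambda^\vee$, act on it by commuting operators $M_\xi$. If $\xi\in\overline C\cap\Lambda^\vee$ and $Y\in C(R)$, the algebraic curve $\zeta\mapsto e^Y\xi(\zeta)$ lies in $T^0$ for $|\zeta|\ge1$. Its local monodromy at infinity is $M_\xi^{\pm1}$, which is therefore quasi-unipotent.

These $\xi$ generate $\Lambda^\vee$. Hence there is an even $N$ such that every $M_{N\xi}$ is unipotent, for every chamber. Write $M_{N\xi}=\exp L(2\pi iN\xi)$, where $L$ is a complex linear map from $V_{\mathbb C}$ to commuting nilpotent operators on $\mathcal S_C$.

Define $\Phi(Y)\in\mathcal S_C^*$ by $\Phi(Y)\gamma'=\langle\gamma'(Y),\omega_p(e^Y)\rangle$. Then $\Phi(Y)e^{-L(Y)}$ is holomorphic on the tube and periodic under $2\pi iN\Lambda^\vee$. It therefore has an absolutely convergent Laurent series
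$$\Phi(Y)e^{-L(Y)}=\sum_{\alpha\in N^{-1}\Lambda}c_\alpha e^{\langle\alpha,Y\rangle}.$$

Let $\xi$ be an edge vector of $\overline C$. By regularity along the curves above, for each $Y\in C(R)$ the function $\sum c_\alpha e^{\langle\alpha,Y\rangle}\zeta^{N\langle\alpha,\xi\rangle}$ has at most a pole at $\zeta=\infty$. If $\langle\alpha,\xi\rangle$ were unbounded above on $\{\alpha: c_\alpha\ne0\}$, infinitely many positive powers of $\zeta$ would have nonzero analytic functions of $Y$ as coefficients. By Baire's theorem these would all be nonzero at some $Y$, a contradiction.

Multiplying by the polynomial $e^{L(Y)}$ gives an expansion for every branch. ∎

## 5. The spectral measure of $Z(\mathfrak g)$

Write $L^2(X)=\int^\oplus H_\pi\otimes\mathcal M_\pi\,dm(\pi)$, with $m$ finite and $\mathcal M_\pi\ne0$. Let $\widetilde G$ be the Borel space of pairs $(\pi,\lambda)$ in which $\lambda\in V_{\mathbb C}$ represents the infinitesimal character of $\pi$. Lift $m$ to a measure $\widetilde m$ on $\widetilde G$ by spreading it uniformly over the finite fibers.

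For $\psi,\phi\in L^2(X)$, let $\mu_{\psi,\phi}$ be the image in $V_{\mathbb C}$ of $\langle\psi_\pi,\phi_\pi\rangle\,d\widetilde m$. The measure $\mu_\phi=\mu_{\phi,\phi}$ is positive and $W$-invariant. For a smooth vector $\phi$,
$$\int\hat z\,d\mu_\phi=\langle\Pi(z)\phi,\phi\rangle\qquad(z\in Z(\mathfrak g)).\tag{2}$$

**Proposition 5.** *There are a dense $(\mathfrak g,K)$-module $\mathcal A\subset L^2(X)$ of smooth $K$-finite vectors and a pair $(\mathcal H,N)$ such that, for every $\phi\in\mathcal A$, the measure $\mu_\phi$ satisfies (a)–(c) of Proposition 3.*

*Proof.* **Step 1: the module.** We omit $\iota$ from matrix expressions and use the Hilbert–Schmidt norm. Let $\Sigma$ be the unit sphere of real $n\times n$ matrices, and let $\kappa:G\to K$ be the Iwasawa projection. Put $B=K\times\Sigma$. This is the real locus of a smooth affine variety, where the polynomials on $K$ are its finite-dimensional matrix coefficients. The formulas
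$$g\cdot(k,v)=\big(\kappa(gk),\,gv/\|gv\|\big),\qquad\beta(g)=\big(\kappa(g),\,g/\|g\|\big)$$
define a Nash action of $G$ on $B$ and an equivariant injection $\beta:G\to B$.

Fix an integer $r$ with $\|g\|^{-r}\in L^1(G)$. For a polynomial $p$ on $B$, put $f_p(g)=\|g\|^{-r}p(\beta(g))$. By the Stone–Weierstrass theorem these functions are dense in $L^1(G)$. If $\beta(g_1)=(k,v)$, then
$$f_p(g^{-1}g_1)=\|g_1\|^{-r}\,\|g^{-1}v\|^{-r}\,p\big(g^{-1}\cdot(k,v)\big).\tag{3}$$
Since $B$ is compact, each $f_p$ is a smooth vector for left translation on $L^1(G)$, and it is $K$-finite. The Lie algebra acts on $B$ by polynomial vector fields, and the derivative of $\|g^{-1}v\|^{-r}$ at $g=1$ is polynomial in $v$. So the $f_p$ form a $(\mathfrak g,K)$-module.

Cutting $X$ into cells, choose a bounded semialgebraic injection $j:X\to\mathbb R^{n'}$ and a semialgebraic half-density $\psi_0\in L^2(X)$ that is positive almost everywhere. The vectors $(q\circ j)\psi_0$, with $q$ a polynomial, are dense in $L^2(X)$. Let $\mathcal A$ be the span of the vectors
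$$\phi_{p,q}=\Pi(f_p)\big((q\circ j)\psi_0\big).$$
It is a dense $(\mathfrak g,K)$-module of smooth $K$-finite vectors.

**Step 2: averaged matrix coefficients are periods.** On $G\times G\times X$ consider the semialgebraic density
$$dm_1(g_1,g_2,o)=\|g_1\|^{-r}\|g_2\|^{-r}\,(\Pi(g_1)\psi_0)(o)\,(\Pi(g_2)\psi_0)(o)\,dg_1\,dg_2.$$
It has finite mass by the Cauchy–Schwarz inequality. By (3), the coefficient $\langle\Pi(g)\phi_{p,q},\phi_{p',q'}\rangle$ equals
$$\int\|g^{-1}v\|^{-r}\,p\big(g^{-1}\cdot(k,v)\big)\,\overline{p'(\beta(g_2))}\;q(j(g_1^{-1}o))\,\overline{q'(j(g_2^{-1}o))}\;dm_1,$$
where $(k,v)=\beta(g_1)$.

The function $\|g^{-1}v\|^{-r}$ and the coordinates of $g^{-1}\cdot(k,v)$ extend to holomorphic Nash functions on a complex neighborhood of $\{1\}\times B$. So for $\phi\in\mathcal A$, the function $c(g)=\langle\Pi(g)\phi,\phi\rangle$ extends holomorphically to a neighborhood of $1$ in $\mathbf G(\mathbb C)$. Define the germ
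$$c^\natural(g)=\int_Uc(ugu^{-1})\,du.$$

Then $c^\natural|_T$ is one of the integrals of §4, for the following data. The measure is $du\,dm_1$ on $U\times G\times G\times X$, and
$$b(u,g_1,g_2,o)=\big(u,\beta(g_1),\beta(g_2),j(g_1^{-1}o),j(g_2^{-1}o)\big)\in U\times B\times B\times\mathbb R^{2n'}.$$
The tuple $a$ consists of $\|g^{-1}v\|^{-r}$ and the coordinates of $g^{-1}\cdot(k,v)$, taken at $g=utu^{-1}$, together with the coordinates of the last three entries of $b$. These data do not depend on $\phi$. Let $\Omega,\mathcal H,N,R$ be given by Proposition 4.

**Step 3: the Laplace transform.** Put $\varpi(\lambda)=\prod_{\alpha>0}\langle\lambda,\alpha\rangle$, the product over the positive roots, and let $\rho$ be half their sum. Define the $W$-invariant holomorphic germ
$$F=\frac{1}{|W|\,\varpi(\rho)}\;\partial(\varpi)\big(\Delta\cdot c^\natural\circ\exp\big).\tag{4}$$
The function $\Delta$ vanishes at $0$ to order $\deg\varpi$, and $(\partial(\varpi)\Delta)(0)=|W|\varpi(\rho)$. Elements of $Z(\mathfrak g)$ commute with conjugation by $U$. Hence (R3) and (2) give
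$$(\partial(\hat z)F)(0)=(zc^\natural)(1)=(zc)(1)=\int\hat z\,d\mu_\phi.\tag{5}$$

By (R1), $\mu_\phi$ satisfies (b), with the subspaces $w\mathfrak a_P^\perp$, $w\in W$. Since $\phi$ is $K$-finite, (R1) and Lemma 1 show that $x$ is bounded on $\operatorname{supp}\mu_\phi$.

On this support, $\langle\lambda,\lambda\rangle=|x|^2-|y|^2$. Apply (5) with $\hat z=\langle\lambda,\lambda\rangle^{2k}$ and use Cauchy's estimates:
$$\int(|x|^2-|y|^2)^{2k}\,d\mu_\phi\le C_0^{\,k+1}(4k)!.$$
Since $\sum_k s^{4k}/(4k)!=(\cosh s+\cos s)/2$ and $x$ is bounded, we get $\int e^{\varepsilon|y|}d\mu_\phi<\infty$ for small $\varepsilon$. This proves (a).

Thus $F_{\mu_\phi}$ is holomorphic on the tube $|\operatorname{Im}Y|<\varepsilon$. Both $F_{\mu_\phi}$ and $F$ are $W$-invariant, and by (5) all their $W$-invariant derivatives agree at $0$. So they coincide near $0$.

The intersection of this tube with $\Omega$ is connected, being the complement of an analytic hypersurface. Continue (4) along a path in it to $C(R)$. There $F_{\mu_\phi}$ is given by (4), with $c^\natural\circ\exp$ replaced by a branch that has an expansion. Differentiation preserves expansions. So does multiplication by $\Delta$, since $N$ is even. This proves (c). ∎

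## 6. Proofs of Theorems A and B

Apply Propositions 3 and 5, and rename $N_1$ as $N$. Enlarge $\mathcal E$ so that it contains every $\mathfrak a_P$ and is stable under $W$ and under intersections. For $E\in\mathcal E$, let $E'$ be the complement in $E$ of the members of $\mathcal E$ properly contained in $E$. The sets $x+iE'$, with $x\in N^{-1}\Lambda$ and $E\in\mathcal E$, are pairwise disjoint. By polarization we have:

> $(*)$ For $\psi,\phi\in\mathcal A$, the measure $\mu_{\psi,\phi}$ is carried by these sets. On each $x+iE'$ it has a density $\varrho_{\psi,\phi}$ that is real analytic on $E$.

Choose a sequence $(\phi_l)$ in $\mathcal A$ that is dense in $L^2(X)$. For almost every $\pi$, some $(\phi_l)_\pi$ is nonzero. So the image of $\widetilde m$ in $V_{\mathbb C}$ is also carried by the sets $x+iE'$, and is absolutely continuous on each.

**The representations over $x+iE'$.** Fix $x$ and $E$. Suppose $\pi\in\widehat G$ has infinitesimal character $x+iy$ with $y\in E'$. By (R1), $\pi=I(P,\sigma,wy)$ with $w\in W$ and $x_\sigma=wx$. Since $y\in E'\cap w^{-1}\mathfrak a_P$, we have $wE\subset\mathfrak a_P$.

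By (R2) applied to $M_P$, only finitely many triples $(P,\sigma,w)$ arise in this way. They give families
$$\pi_j(y)=I(P_j,\sigma_j,w_jy)\qquad(y\in E),$$
each with at least one irreducible member. In the compact picture, $\pi_j(y)$ acts on a fixed $K$-module $I_j$, and elements of $\mathcal R$ act by finite matrices that are polynomial in $y$.

By (R2), irreducibility is a countable conjunction of Zariski open conditions. So each $\pi_j(y)$ is irreducible for almost all $y$. The traces of two families on $\mathcal R$ either agree identically or differ for almost all $y$. Keep one family for each trace function, say $\pi_1,\dots,\pi_k$.

For $y$ in a conull Borel set $E''\subset E'$, the representations $\pi_1(y),\dots,\pi_k(y)$ now list, without repetition, the elements of $\widehat G$ with infinitesimal character $x+iy$. The part of $\widetilde G$ over $x+iE''$ is thus Borel isomorphic to $k$ copies of $E''$. On the $j$-th copy, $\widetilde m=d_j(y)\,dy$ for some density $d_j$.

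**Each $d_j$ is zero almost everywhere or positive almost everywhere.** Let $\phi\in\mathcal A$. Choose $e$ with $e\phi=\phi$ and $eI_j\neq0$ for all $j$. For $u\in e\mathcal Re$ and almost all $y$,
$$\varrho_{u\phi,\phi}(y)=\sum_jd_j(y)\,\big\langle(\pi_j(y)(u)\otimes1)\phi_{\pi_j(y)},\,\phi_{\pi_j(y)}\big\rangle.$$
At any $y_0\in E''$, the map $e\mathcal Re\to\prod_j\operatorname{End}(eI_j)$ is onto, by (R2) and the density theorem. Choose elements $u_i$ whose images at $y_0$ form a basis.

Fix $j_0$. By Cramer's rule there are rational functions $r_i$ on $E$ such that $\sum_ir_i(y)\pi_j(y)(u_i)$ is the identity of $eI_j$ for $j=j_0$ and is zero otherwise. Therefore, almost everywhere,
$$d_{j_0}(y)\,\|\phi_{\pi_{j_0}(y)}\|^2=\sum_ir_i(y)\,\varrho_{u_i\phi,\phi}(y).$$
By $(*)$, the right side is a real analytic function on $E$ divided by a polynomial. If $d_{j_0}$ is positive on a set of positive measure, this function is not identically zero for some $\phi=\phi_l$. It is then nonzero almost everywhere, and so is $d_{j_0}$.

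**Proof of Theorem A.** Let $\mathfrak S$ consist of the series $(P_j,\sigma_j,w_jE)$ with $d_j>0$ almost everywhere, as $x$ and $E$ vary. We have just proved (2). Statement (1) follows from the construction, Lemma 1 and (R2).

For (3) we use the $C^*$-algebra argument of [BHY, §3.3] and [AHNS]. Let $\mathfrak s=(P,\sigma,E)$ be a series. Admissibility and the Riemann–Lebesgue lemma, applied to $K$-finite test functions, show that its members define a homomorphism
$$C^*(G)\to C_0(E,\mathcal K),$$
where $\mathcal K$ denotes the compact operators in the compact picture.

By continuity in $\nu$, the kernel of this homomorphism is that of $\int^\oplus\pi\,dm_{\mathfrak s}(\pi)$. So $\operatorname{supp}m_{\mathfrak s}$ is the spectrum of its image. Every irreducible representation of a $C^*$-subalgebra embeds in the restriction of an irreducible representation of the ambient algebra [Di, 2.10.2]. Hence $\operatorname{supp}m_{\mathfrak s}$ is exactly the set of irreducible subrepresentations of members of $\mathfrak s$.

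The representations containing a given $K$-type form an open subset of $\widehat G$. By (1), the closed sets $\operatorname{supp}m_{\mathfrak s}$ therefore form a locally finite family. Their union is closed, and by (2) it equals $\widehat G_X$. ∎

**Proof of Theorem B.** Suppose $\pi\in\operatorname{supp}m_{\mathfrak s}$ for some $\mathfrak s\in\mathfrak S$ with $E\not\subset\mathfrak a_G$. Comparing infinitesimal characters, the $\nu\in E$ for which $I(P,\sigma,\nu)$ is a twist of $\pi$ lie in finitely many cosets of $E\cap\mathfrak a_G$. This is a null set. Every neighborhood of $\pi$ in $\widehat G_X$ has positive $m_{\mathfrak s}$-measure, so (i) fails.

Otherwise every series in $\mathfrak S$ whose support contains $\pi$ has $E\subset\mathfrak a_G$. The members of such a series are twists of one another, so they are all irreducible twists of $\pi$. By local finiteness, the union of the supports of the other series is closed, and it misses $\pi$. So (i) holds.

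If the center is compact, (i) says that $\pi$ is an isolated point of $\operatorname{supp}m$. It is then an atom of $m$, and hence a subrepresentation of $L^2(X)$. ∎

## 7. Proof of Theorem C

We apply Theorems A and B to finitely many nonhomogeneous spaces.

Consider the tuples $s=(Z_1,\dots,Z_k)$ of linearly independent nilpotent matrices in $\mathfrak g$ that span a subalgebra. For each $k\le\dim\mathfrak g$ they form a semialgebraic set. The span, being generated by nilpotent matrices, is the Lie algebra of a connected algebraic subgroup $\mathbf H_s$.

The polynomial map $(c_i)\mapsto\prod\exp(c_iZ_i)$ from $\mathbb C^k$ to $\mathbf H_s(\mathbb C)$ is dominant. So every element of $\mathbf H_s(\mathbb C)$ is a product of two of its values. The groups $\iota^{-1}(\mathbf H_s(\mathbb R))$, and hence their identity components $H_s$, therefore form a semialgebraic family.

Embed $G$ semialgebraically as a closed subset of a Euclidean space. A locally bounded, fiberwise continuous semialgebraic function becomes continuous after a finite partition of the base [vdD, Chapter 6, §2]. Apply this to $(s,g)\mapsto\operatorname{dist}(g,H_s)$. The parameter sets split into finitely many cells $S$ on which $s\mapsto H_s$ is continuous for the Chabauty topology.

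By semialgebraic choice, $X_S=\bigsqcup_{s\in S}G/H_s$ is a semialgebraic $G$-space, and
$$L^2(X_S)=\int_S^\oplus L^2(G/H_s)\,ds.$$
By Fell's continuity theorem [Fe, Theorem 4.2], the norm of any $f\in C^*(G)$ on $L^2(G/H_s)$ is lower semicontinuous in $s$. If it vanishes for almost all $s$, it vanishes for all $s$. So every $L^2(G/H_s)$, $s\in S$, is weakly contained in $L^2(X_S)$. Let $N_G$ be a common multiple of the integers that Theorem A gives for the spaces $X_S$.

Now let $H$ and $\tau$ be as in (1). The span of all noncompact simple subalgebras of $\mathfrak h$ is $\operatorname{Ad}(H)$-stable, hence an ideal, and it is spanned by nilpotent matrices. So it is the Lie algebra of some $H_s$, which is normal in $H$.

The connected group $H^0/H_s$ has no noncompact simple Levi factor, so it is amenable. Hence $H/H_s$ is amenable. A finite-dimensional unitary representation kills every noncompact simple subalgebra, so $\tau$ is trivial on $H_s$. It is therefore weakly contained in $L^2(H/H_s)$.

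Inducing to $G$, we find that $\operatorname{Ind}_H^G\tau$ is weakly contained in $L^2(G/H_s)$, and hence in some $L^2(X_S)$. Statement (1) follows from Theorems A and B for $X_S$.

For (2), an irreducible subrepresentation of $L^2(G/H)$ is an atom of its Plancherel measure. A series with $E\ne0$ has no atoms. So Theorem A for $G/H$ shows that the infinitesimal character is real, and by (1) it lies in $N_G^{-1}\Lambda$. The finiteness statement follows from (R1), Lemma 1 and (R2). ∎

## Appendix: (R1) in Harish-Chandra's class

The book [Kn] works with linear groups. The standard argument for (R1) uses only the Langlands classification and the theory of intertwining operators, which hold in our class [Wa]. We recall it.

Let $\pi\in\widehat G$ be the Langlands quotient attached to $\eta\in\mathfrak a$ and an irreducible tempered representation $\tau$ of $L_\eta=Z_G(\eta)$. Then $\tau$ is a summand of a representation induced from $\delta\otimes e^{i\nu}$, with $\delta$ in the discrete series and $\nu\in\mathfrak a$. Put $L=Z_G(\nu)$.

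By Harish-Chandra's completeness theorem, the commuting algebra of this induced representation is spanned by operators attached to Weyl elements fixing $(\delta,\nu)$. These elements lie in $L$. So induction from $L\cap L_\eta$ to $L_\eta$ identifies the commuting algebras, and $\tau$ is induced from a unique irreducible constituent $\tau'$ on $L\cap L_\eta$.

The Langlands operator with image $\pi$ factors through the parabolic subgroups defined by
$$\eta+\epsilon\nu,\qquad\nu+\epsilon\eta,\qquad\nu-\epsilon\eta,\qquad-\eta+\epsilon\nu,$$
for small $\epsilon>0$. The two outer factors involve only roots with $\langle\alpha,\nu\rangle\neq0$. They are invertible, because rank-one intertwining operators for $\delta$ are invertible at nonreal parameters. The middle factor is induced from the Langlands operator of $(\tau',\eta)$ on $L$. So $\pi$ is induced from the Langlands quotient $J$ of $(\tau',\eta)$.

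Since $\pi$ is Hermitian, some $k\in K$ carries $(\tau,\eta)$ to $(\tau,-\eta)$. By Langlands' disjointness theorem we can adjust $k$ by an element of $K\cap L_\eta$ so that it fixes $(\delta,\nu)$. Then $k\in L$ and $k$ fixes $\tau'$, so $J$ is Hermitian.

The induced form is a multiple of the inner product of $\pi$, so the form on $J$ is definite. Thus $J=\sigma\otimes e^{i\nu}$ with $\sigma$ unitary. The infinitesimal character of $\sigma$ is that of $\delta$ plus $\eta$, which is real. After conjugation the parabolic subgroup is standard.
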